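# The Optimal Order of Quasi-Superactivation of the Holevo Capacity

Claude

*Autonomous unpublished manuscript*

Two quantum channels of exactly zero classical capacity remain useless when combined, but two channels of very small Holevo capacity $\chi$ need not. We determine how strong this effect can be. The largest possible value of $\chi(\mathcal N\otimes\mathcal M)/(\chi(\mathcal N)+\chi(\mathcal M))$ is of order $m$ for output dimension $m$. For input dimension $d$ it is of order $\sqrt d$, up to logarithmic factors. The lower bounds come from channels with Holevo capacity $O(1/m)$ or $O(\sqrt{\ln d/d})$. With the help of an entangled auxiliary input, two uses of such a channel deliver a bit without error half of the time and report an erasure otherwise. The upper bounds hold for all finite-dimensional channels.

# 1 Introduction

Entanglement can make two channels more useful together than they are apart. The extreme case is *superactivation*, in which two zero capacities combine into a positive one. It occurs for the quantum capacity [2], the zero-error capacity [3] and the private capacity [4].

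Gyongyosi and Imre [1] claimed a similar effect for classical communication and called it *quasi-superactivation*. They asserted that two channels of zero classical capacity, supplied with an entangled auxiliary input, can carry up to $0.3354$ bits. This claim is false, as we explain in Section 2.3. A quantitative question remains: *how small can two Holevo capacities be if the pair is to carry a fixed amount of information?*

Hastings [7] showed that the Holevo capacity is not additive, and simpler proofs followed [9,10]. Recently Wang [12] obtained channels whose Holevo capacity tends to zero while that of two uses diverges. Explicit channels with unbounded gains are given in [13], and much smaller counterexamples in [14,15]. Fang [15] also reports later preprints of Wang with additive gaps linear in the number of qubits, which we know only from that report.

These works concern the difference between the joint and individual capacities. For the *ratio*, the estimates in [7,9,10,12,14] compare a gain of order $(\ln K)/K$ with a single-use cost of order $1/K$, where $K$ is the output dimension of one building block. They therefore certify a logarithmic factor. In the other direction, the bound of Wolff et al. [16] on entanglement assistance limits the ratio to roughly the square of the input dimension. We know of no earlier determination of its order.

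Let $R_{\rm out}(m)$ and $R_{\rm in}(d)$ be the suprema of $\chi(\mathcal N\otimes\mathcal M)/(\chi(\mathcal N)+\chi(\mathcal M))$ over channels with output dimension at most $m$ and input dimension at most $d$, respectively. We prove that, for an absolute constant $c>0$, $m\ge2$ and $d\ge12$,

$$
\frac{m-1}{295}\le R_{\rm out}(m)\le 22m+1,\qquad
c\sqrt{\frac d{\ln d}}\le R_{\rm in}(d)\le10^4\sqrt d\,(\ln d)^2 .
$$

Our construction uses several known ingredients:

- complements of random-unitary channels, fed with a maximally entangled state [7,8];
- norm estimates from concentration of measure [9] and from Haagerup's inequality [10];
- products of free groups [11,12].

The gain has a different origin from that in [7]. We arrange for half of all pairs of noise operators to commute, so that the two orders of each such pair interfere. Related interference appears in the quantum switch [17] and for correlated noise [18]. Those settings alter the way channels are composed, whereas we use the ordinary tensor product.

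Section 2 fixes notation and disposes of exact quasi-superactivation. Section 3 describes our channel. Section 4 contains the theorems and their proofs, Section 5 derives the orders displayed above, and Section 6 says what remains open. Standard facts are collected in the Supplementary Information.

# 2 Preliminaries

All systems are finite-dimensional, and information is measured in nats. We write $\|\cdot\|$ for the operator norm, $\|\cdot\|_2$ for the Euclidean or Hilbert–Schmidt norm, and $E_{ij}=|i\rangle\langle j|$.

## 2.1 Relative Entropy and the Holevo Capacity

Let $D(\omega\|\sigma)=\operatorname{Tr}\omega(\ln\omega-\ln\sigma)$ and $I(B:B')_\omega=D(\omega\|\omega_B\otimes\omega_{B'})$. The Holevo capacity of a channel is

$$
\chi(\mathcal N)=\max_{\{p_x,\rho_x\}}\sum_xp_xD\big(\mathcal N(\rho_x)\,\|\,\mathcal N(\bar\rho)\big),\qquad \bar\rho=\sum_xp_x\rho_x. \tag{1}
$$

Pure states suffice in the maximum. Processing before or after the channel cannot increase $\chi$. For each ensemble, replacing $\mathcal N(\bar\rho)$ by another state can only increase the sum in (1).

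## 2.2 Classical Capacity of a Pair of Channels

The number $\chi(\mathcal N)$ is the optimal rate with product inputs [5,6]. It is the quantity called classical capacity in Eq. (2) of [1]. With unrestricted inputs the optimal rate is $C(\mathcal N)=\sup_k\chi(\mathcal N^{\otimes k})/k$.

Take $\mathcal N:A\to B$ and $\mathcal M:A'\to B'$. In (1) for $\mathcal N\otimes\mathcal M$, replace the average output by the product of its marginals. The identity
$$D(\omega\|\alpha\otimes\beta)=I(B:B')_\omega+D(\omega_B\|\alpha)+D(\omega_{B'}\|\beta)$$
then gives

$$
\chi(\mathcal N\otimes\mathcal M)\le\chi(\mathcal N)+\chi(\mathcal M)+\max_{\psi\ \rm pure}I(B:B')_{(\mathcal N\otimes\mathcal M)(\psi)}. \tag{2}
$$

## 2.3 Channels of Exactly Zero Capacity

If $\chi(\mathcal N)=0$, all outputs of $\mathcal N$ coincide, so $\mathcal N(Z)=(\operatorname{Tr}Z)\sigma$ for a fixed state $\sigma$. Then $(\mathcal N\otimes\mathcal M)(\rho)=\sigma\otimes\mathcal M(\rho_{A'})$ for every input, entangled or not. Hence $\chi(\mathcal N\otimes\mathcal M)=\chi(\mathcal M)$. The same argument for tensor powers gives $C(\mathcal N\otimes\mathcal M)=C(\mathcal M)$.

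In [1] the message first passes through two such channels. The auxiliary state and the cloners that follow do not depend on the message, so neither does the final output. The positive rate in [1] comes from its Eq. (76), which assigns different intermediate states to the two messages and contradicts its Eq. (38). If the auxiliary state may depend on the message, it is part of the channel input, and the preceding paragraph applies to the enlarged channels.

We therefore exclude pairs with $\chi(\mathcal N)=\chi(\mathcal M)=0$ from the suprema defining $R_{\rm out}$ and $R_{\rm in}$.

## 2.4 Quadratic Forms of the Relative Entropy

Let $P,P'$ be positive definite with eigenvalues $p_i,p'_j$, and let $X_{ij}$ be the entries of $X$ between their eigenbases. For $0<u<1$ put

$$
Q^u_{P,P'}(X)=\sum_{i,j}\frac{|X_{ij}|^2}{up_i+(1-u)p'_j},\qquad
J_{P,P'}(X)=\int_0^1Q^u_{P,P'}(X)\,du=\sum_{i,j}\ell(p_i,p_j')|X_{ij}|^2 .
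$$

Here $\ell(x,y)=(\ln x-\ln y)/(x-y)$ and $\ell(x,x)=1/x$. We write a single subscript when $P=P'$, and let $F_P$ denote $Q^u_P$ at $u=\frac12$. The following facts are standard (see [19,20] and Section A.1).

All these forms are nonincreasing in $P$ and $P'$, homogeneous of degree $-1$ in $(P,P')$, and $F_P\le J_P$. For Hermitian $X$,

$$
F_P(X)=\max_{L=L^\dagger\ne0}\frac{(\operatorname{Tr}LX)^2}{\operatorname{Tr}PL^2}. \tag{3}
$$

For states $\sigma>0$ and $\omega=\sigma+X$,

$$
D(\omega\|\sigma)=\int_0^1(1-t)J_{\sigma+tX}(X)\,dt\le J_\sigma(X), \tag{4}
$$

$$
D(\omega\|\sigma)\ge\tfrac38J_\sigma(X)\quad\text{if }\omega\le2\sigma. \tag{5}
$$

Finally, let $p,q$ be the outcome distributions of one measurement on two outputs of $\mathcal N$. Then [21]

$$
\sum_z\frac{(p_z-q_z)^2}{p_z+q_z}\le4\chi(\mathcal N). \tag{6}
$$

# 3 Classical Communication over Links of Vanishing Holevo Capacity

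Let $S=S_0\sqcup S_1$ be a finite set, and write $e(s)=j$ for $s\in S_j$. Give $s$ the weight $w_s=1/(2|S_{e(s)}|)$, so that each part has total weight $\frac12$. Let $(V_s)_{s\in S}$ be unitaries on an auxiliary space $\mathcal H$ such that

$$
V_sV_t=V_tV_s\qquad(s\in S_0,\ t\in S_1). \tag{7}
$$

Put $V_s^{(0)}=V_s$, $V_s^{(1)}=(-1)^{e(s)}V_s$ and $V_s^{(2)}=V_s^T$.

The channel $\mathcal W$ has input $\mathbb C^3\otimes\mathcal H$. It measures the first register and obtains $z\in\{0,1,2\}$. It then applies the isometry

$$
|\psi\rangle\mapsto\sum_{s\in S}\sqrt{w_s}\,|s\rangle_B\otimes V_s^{(z)}|\psi\rangle_E \tag{8}
$$

and discards $E$. For a given $z$, the output has entries

$$
\langle s|\mathcal W_z(\rho)|t\rangle=\sqrt{w_sw_t}\,\operatorname{Tr}\big(\rho\,V_t^{(z)\dagger}V_s^{(z)}\big). \tag{9}
$$

We enforce (7) in two ways.

*Setting I.* Here $\mathcal H=\mathbb C^n$. The part $S_0$ consists of the identity alone, and $S_1$ consists of unitaries $U_1,\dots,U_K$. The input dimension is $3n$ and the output dimension is $K+1$.

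*Setting II.* Here $\mathcal H=\mathbb C^n\otimes\mathbb C^{n'}$. The part $S_0$ consists of $U_1\otimes I,\dots,U_K\otimes I$, and $S_1$ consists of $I\otimes U'_1,\dots,I\otimes U'_K$. The output dimension is $m=2K$.

For suitable unitaries, the off-diagonal entries of (9) are small on every input, so one use carries almost nothing. When two uses share a maximally entangled auxiliary input, their environments record only the product $V_sV_t$. By (7), this record does not reveal which use applied which factor, and the resulting coherence can carry a bit.

# 4 Theorems and Proofs

## 4.1 Proof of Quasi-Superactivation

**Theorem 1.** *(i) There is an absolute constant $c_0$ such that, for all $2\le K\le n$, the unitaries in Setting I can be chosen so that*
$$\chi(\mathcal W)\le c_0\Big(\frac{\ln K}K+\frac Kn\Big).$$
*(ii) For every even $m$, the dimensions and unitaries in Setting II can be chosen so that $\chi(\mathcal W)\le51/m$.*

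Both parts start from the same estimate. Every output of $\mathcal W$ is a mixture of states (9). Use $\operatorname{diag}(w_s)$ as the reference state in (1). Convexity of $D$ and (4) give

$$
\chi(\mathcal W)\le\max_{z,\rho}\sum_{s\ne t}w_sw_t\,\ell(w_s,w_t)\,\big|\operatorname{Tr}\rho V_t^{(z)\dagger}V_s^{(z)}\big|^2. \tag{10}
$$

The sum is the same for $z=0$ and $z=1$. We also use the following duality, valid for any operators $A_\alpha$ and any state $\rho$:

$$
\Big\|\sum_\alpha x_\alpha A_\alpha\Big\|\le\kappa\|x\|_2\ \text{ for all }x\quad\Longrightarrow\quad\sum_\alpha|\operatorname{Tr}\rho A_\alpha|^2\le\kappa^2. \tag{11}
$$

*First Part of Proof of Theorem 1.*

**Lemma 1.1.** For $2\le K\le n$ there are unitaries $U_1,\dots,U_K$ on $\mathbb C^n$ such that both $(U_i)$ and $(U_i^T)$ satisfy, for all coefficients,

$$
\Big\|\sum_ix_iU_i\Big\|\le16\|x\|_2, \tag{12}
$$

$$
\Big\|\sum_{i\ne j}x_{ij}U_i^\dagger U_j\Big\|\le256\sqrt{11+5K^2/n}\;\|x\|_2. \tag{13}
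$$

*Proof of Lemma 1.1.* Take the $U_i$ independent and Haar distributed. We use the net and tail estimates of Section A.2.

For fixed unit vectors $x,\varphi,\psi$, the tail estimate gives
$$\Pr\Big[\operatorname{Re}\sum_ix_i\langle\varphi,U_i\psi\rangle>4\Big]\le e^{-16n}.$$
The three nets contain at most $9^{4n+2K}\le e^{13.2n}$ triples. So (12) fails with probability at most $e^{-2.8n}$.

For (13), average over all subsets $T\subseteq\{1,\dots,K\}$:

$$
\sum_{i\ne j}x_{ij}U_i^\dagger U_j=4\cdot2^{-K}\sum_T\ \sum_{i\in T,\,j\notin T}x_{ij}U_i^\dagger U_j. \tag{14}
$$

Fix $T$ and unit vectors $x,\varphi,\psi$. The matrix element of the inner sum between $\varphi$ and $\psi$ is $\sum_{i\in T}\langle U_i\varphi,v_i\rangle$, where $v_i=\sum_{j\notin T}x_{ij}U_j\psi$.

Condition on $(U_j)_{j\notin T}$. If this subfamily obeys (12), then $\sum_i\|v_i\|_2^2\le256$. In that case the real part of the matrix element exceeds $\tau=16\sqrt{11+5K^2/n}$ with conditional probability at most $e^{-11n-5K^2}$.

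There are at most $2^K9^{4n+2K^2}\le e^{9.5n+4.4K^2}$ choices of $T$ and net points. So, apart from an event of probability at most $e^{-1.5n}$, inequality (12) implies that every inner sum in (14) has norm at most $4\tau\|x\|_2$. This gives (13).

The transposes are also independent Haar unitaries. The total failure probability is therefore at most $2(e^{-2.8n}+e^{-1.5n})<1$. ∎

In Setting I the weights are $\frac12$ and $\frac1{2K}$. Equations (10)–(13) give

$$
\chi(\mathcal W)\le\frac{\ln K}{K-1}\cdot16^2+\frac1{2K}\cdot256^2\Big(11+\frac{5K^2}n\Big),
$$

which proves (i).

*Second Part of Proof of Theorem 1.*

We use the results quoted in Section A.3. For large $n$ they provide unitaries such that both $(U_i)$ and $(U_i^T)$ satisfy

$$
\Big\|\sum_ix_iU_i\Big\|\le2.01\|x\|_2,\qquad\Big\|\sum_{i\ne j}x_{ij}U_i^\dagger U_j\Big\|\le3.01\|x\|_2. \tag{15}
$$

Fix this $n$. For large $n'$ they provide unitaries $U'_j$ with the same properties which also satisfy, for all $n\times n$ matrices $b_j$,

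$$
\Big\|\sum_jb_j\otimes U_j'\Big\|\le2.01\Big(\sum_j\|b_j\|^2\Big)^{1/2}.
$$

Taking $b_j=\sum_ix_{ij}U_i^\dagger$ gives $\|\sum_{i,j}x_{ij}U_i^\dagger\otimes U'_j\|\le2.01^2\|x\|_2$. The same bound holds for the transposed families, because transposition preserves the norm.

All weights equal $1/m$. Applying (11) to the two diagonal and two off-diagonal blocks in (10) gives

$$
\chi(\mathcal W)\le\frac{2\cdot3.01^2+2\cdot2.01^4}m\le\frac{51}m .
$$

*End of Proof of Theorem 1.* ∎

**Theorem 2.** *For any unitaries satisfying (7), two uses of $\mathcal W$ simulate a binary erasure channel with erasure probability $\frac12$. Consequently $\chi(\mathcal W\otimes\mathcal W)\ge\frac12\ln2$.*

*Proof.* To send $z\in\{0,1\}$, Alice sets the first control register to $z$ and the second to $2$. She prepares the two auxiliary inputs in the standard maximally entangled state $|\Phi\rangle$.

Since $(V_s\otimes V_t^T)|\Phi\rangle=(V_sV_t\otimes I)|\Phi\rangle$, the joint state of outputs and environments is

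$$
\sum_{s,t}\sqrt{w_sw_t}\,(-1)^{z\,e(s)}|s,t\rangle_{BB'}\otimes(V_sV_t\otimes I)|\Phi\rangle .
$$

Bob makes the two-outcome measurement that asks whether $e(s)=e(t)$. If the answer is yes, he declares an erasure. This has probability $\frac12$ for either $z$. Otherwise, by (7), the unnormalized state is

$$
\sum_{s\in S_0,\,t\in S_1}\sqrt{w_sw_t}\,\big(|s,t\rangle+(-1)^z|t,s\rangle\big)\otimes(V_sV_t\otimes I)|\Phi\rangle .
$$

This is an eigenvector of the swap of $B$ and $B'$ with eigenvalue $(-1)^z$. Measuring the swap reveals $z$ with certainty.

*End of Proof of Theorem 2.* ∎

## 4.2 Proof of Optimality

**Theorem 3.** *Let $a=\chi(\mathcal N)$ and $b=\chi(\mathcal M)$.*

*(i) If both output dimensions are at most $m$, then*
$$\chi(\mathcal N\otimes\mathcal M)\le(22m+1)(a+b).$$

*(ii) If at least one input dimension is at most $d$, where $d\ge2$, then*
$$\chi(\mathcal N\otimes\mathcal M)\le10^4\sqrt d\,(\ln d)^2(a+b).$$

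By (2), it suffices to bound $I(B:B')_\omega$ for $\omega=(\mathcal N\otimes\mathcal M)(\psi)$ with $\psi$ pure. A little depolarizing noise at each output does not increase $a$ or $b$, and mutual information is continuous. We therefore assume, also in the lemmas, that the channels map all states to positive definite states.

*First Part of Proof of Theorem 3.*

The first lemma controls the correlation of an output with a reference system, one pair of basis vectors at a time.

**Lemma 3.1.** Let $\Lambda$ be a channel with input $\mathbb C^r$, and let $p$ be a strictly positive probability vector. Put

$$
Y=\sum_{i,j}\sqrt{p_ip_j}\,E_{ij}\otimes\Lambda(E_{ij}),\qquad Y_0=\sum_ip_iE_{ii}\otimes\Lambda(E_{ii}).
$$

Then $J_{Y_0}(Y-Y_0)\le44(r-1)\chi(\Lambda)$, and the mutual information of $Y$ is at most $44r\chi(\Lambda)$.

*Proof of Lemma 3.1.* Write $P_i=\Lambda(E_{ii})$ and fix $i\ne j$. Let

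$$
\Gamma=\tfrac12\sum_{k,l\in\{i,j\}}E_{kl}\otimes\Lambda(E_{kl}),\qquad \bar P=\tfrac12(P_i+P_j),
$$

and let $\Gamma_0$ be the block-diagonal part of $\Gamma$.

Let $\tau_1,\tau_2,\tau_3$ be the Pauli matrices on the span of $|i\rangle$ and $|j\rangle$, and put $T_k=\Lambda(\tau_k)/2$. Both $\bar P+T_k$ and $\bar P-T_k$ are outputs of $\Lambda$, and both are at most $2\bar P$. So (1) and (5) give $J_{\bar P}(T_k)\le\frac83\chi(\Lambda)$.

We have $\Gamma\le2\Gamma_0$ and $\Gamma-\frac I2\otimes\bar P=\frac12\sum_k\tau_k^T\otimes T_k$. By (5) and (4),

$$
\tfrac38J_{P_i,P_j}(\Lambda(E_{ij}))=\tfrac38J_{\Gamma_0}(\Gamma-\Gamma_0)\le D(\Gamma\|\Gamma_0)\le D\big(\Gamma\,\|\,\tfrac I2\otimes\bar P\big)\le\sum_{k=1}^3J_{\bar P}(T_k)\le8\chi(\Lambda).
$$

The second inequality holds because $D(\Gamma\|\beta)=D(\Gamma\|\Gamma_0)+D(\Gamma_0\|\beta)$ for every block-diagonal state $\beta$. Thus $J_{P_i,P_j}(\Lambda(E_{ij}))\le22\chi(\Lambda)$.

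Since $Y_0$ is block diagonal, monotonicity and homogeneity give

$$
J_{Y_0}(Y-Y_0)=\sum_{i\ne j}p_ip_jJ_{p_iP_i,\,p_jP_j}(\Lambda(E_{ij}))\le22\chi(\Lambda)\sum_{i\ne j}\max(p_i,p_j)\le44(r-1)\chi(\Lambda).
$$

Let $\pi$ be the product of the marginals of $Y$. The mutual information of $Y$ is $D(Y\|Y_0)+D(Y_0\|\pi)$. The first term is at most $J_{Y_0}(Y-Y_0)$ by (4). The second is the Holevo quantity of the ensemble $\{p_i,P_i\}$, so it is at most $\chi(\Lambda)$. ∎

The state $(\mathrm{id}\otimes\mathcal M)(\psi)$ is an extension of $\omega_{B'}$. It therefore arises from a purification of $\omega_{B'}$ by applying some channel $\Lambda_0$ to the purifying system, whose dimension is at most $m$.

Lemma 3.1 with $\Lambda=\mathcal N\circ\Lambda_0$ gives $I(B:B')\le44ma$. By symmetry, $I(B:B')\le44mb$. Averaging these two bounds and using (2) proves (i).

*Second Part of Proof of Theorem 3.*

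Lemma 3.1 alone would give a factor of order $d$. To reach $\sqrt d$ we must use the noise of both channels. We first show that a channel of small Holevo capacity strongly contracts the form $F$.

**Lemma 3.2.** Let $\rho>0$ be an input state and $\sigma_B=\mathcal N(\rho)$. For every operator $Z$,

$$
F_{\sigma_B}\big(\mathcal N(Z)-(\operatorname{Tr}Z)\sigma_B\big)\le7a\,F_\rho(Z).
$$

*Proof of Lemma 3.2.* We have $F_\rho(Z-(\operatorname{Tr}Z)\rho)=F_\rho(Z)-|\operatorname{Tr}Z|^2$. Also, $F$ is additive over the Hermitian and anti-Hermitian parts. So we may assume that $Z$ is Hermitian and traceless, with $F_\rho(Z)=1$.

Write $Z=\frac12(L\rho+\rho L)$ with $L$ Hermitian. Then $\operatorname{Tr}\rho L=0$ and $\operatorname{Tr}\rho L^2=1$. Hence the following are states:

$$
\rho_1=L\rho L,\qquad\rho_\pm=\tfrac12(I\pm L)\rho(I\pm L)=\tfrac12(\rho+\rho_1)\pm Z .
$$

Let $O=\sum_zo_z\Pi_z$ be the spectral decomposition of an output observable. Let $p_z,q_z,v_z$ be the values of $\operatorname{Tr}\Pi_z\mathcal N(\cdot)$ at $\rho,\rho_1,Z$. Cauchy–Schwarz gives $v_z^2\le p_zq_z$. It follows that

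$$
\frac{v_z^2}{p_z}\le\frac{3v_z^2}{p_z+q_z}+\frac{(p_z-q_z)^2}{p_z+q_z}.
$$

Indeed, this is equivalent to $v_z^2(q_z/p_z-2)\le(p_z-q_z)^2$, whose left side is either nonpositive or at most $q_z(q_z-2p_z)$.

Apply (6) to the pairs $(\rho_+,\rho_-)$ and $(\rho,\rho_1)$. This gives $\sum_zv_z^2/p_z\le3a+4a$. Therefore
$$(\operatorname{Tr}O\mathcal N(Z))^2=\Big(\sum_zo_zv_z\Big)^2\le7a\operatorname{Tr}\sigma_BO^2,$$
and (3) completes the proof. ∎

Write $|\psi\rangle=\sum_{i=1}^r\sqrt{p_i}\,|ii\rangle$ with all $p_i>0$ and $r\le d$. Restrict both inputs to the Schmidt supports, and set

$$
\rho=\operatorname{diag}(p),\qquad\sigma_B=\mathcal N(\rho),\qquad\sigma_{B'}=\mathcal M(\rho),\qquad\sigma=\sigma_B\otimes\sigma_{B'},
$$

$$
X=\omega-\sigma,\qquad Y=(\mathrm{id}\otimes\mathcal M)(\psi),\qquad\pi=\rho\otimes\sigma_{B'} .
$$

We work in eigenbases of $\sigma_B$ and $\sigma_{B'}$, with eigenvalues $x_k$ and $y_l$. For an operator $Z$ on $AB'$, define
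$$\widetilde Z=(\mathcal N\otimes\mathrm{id})(Z)-\sigma_B\otimes\operatorname{Tr}_AZ.$$
Then $\widetilde Y=X$. Applying Lemma 3.2 to the $(l,l')$ block of $Z$ gives

$$
\sum_{k,k'}\frac{|\widetilde Z_{kl,k'l'}|^2}{x_k+x_{k'}}\le7a\sum_{i,j}\frac{|Z_{il,jl'}|^2}{p_i+p_j}. \tag{16}
$$

The next lemma is the source of the square root. We split $Y$ into a part bounded by $4\sqrt d\,\pi$, which $\mathcal N$ contracts, and a remainder, which is small because $b$ is small. The splitting is a variant of the smoothing of Datta and Renner [22].

**Lemma 3.3.** The number $\theta=F_{\omega+\sigma}(X)$ satisfies $\theta\le900\sqrt d\,(a+b)$.

*Proof of Lemma 3.3.* Let $h=4\sqrt d$. Let $\Delta$ be the positive part of $Y-h\pi$, let $\Pi$ be its support projector, and put $w=\operatorname{Tr}\Delta\le1$.

*Step 1: the remainder is small.* Let $Y_0$ be as in Lemma 3.1 with $\Lambda=\mathcal M$. Put $f=\operatorname{Tr}\Pi Y$, $f_0=\operatorname{Tr}\Pi Y_0$ and $g=\operatorname{Tr}\Pi\pi$.

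By (3) and Lemma 3.1, $(f-f_0)^2\le44db\,f_0$. Hence $f\le(1+\sqrt d)f_0+11\sqrt d\,b$.

We also have $D(Y_0\|\pi)\le b$. Measure $\Pi$, and use that classical relative entropy dominates the squared Hellinger distance. This gives $(\sqrt{f_0}-\sqrt g)^2\le b$, so $f_0\le2g+2b$. Combining these estimates,

$$
w=f-hg\le15\sqrt d\,b. \tag{17}
$$

*Step 2: the bounded part is contracted.* Put $G=h\pi+\Delta$, so that $G\ge Y$. Define

$$
\xi=Y^{1/2},\qquad\xi_1=h\pi G^{-1}\xi,\qquad\xi_2=\Delta G^{-1}\xi .
$$

Then $\xi=\xi_1+\xi_2$. Since $PG^{-1}P\le P$ whenever $0\le P\le G$, we have

$$
Z:=\xi_1\xi_1^\dagger\le h\pi,\qquad\xi_2\xi_2^\dagger\le\Delta .
$$

Thus $\|\xi_2\|_2^2\le w$ and $\|\xi_1\|_2\le2$. It follows that $\operatorname{Tr}Z\pi^{-1}Z\le h\operatorname{Tr}Z\le4h$.

Now use $x_ky_l+x_{k'}y_{l'}\ge(x_k+x_{k'})\min(y_l,y_{l'})$ together with (16):

$$
\begin{aligned}
F_\sigma(\widetilde Z)&\le14a\sum_{i,j,l,l'}\frac{|Z_{il,jl'}|^2}{(p_i+p_j)\min(y_l,y_{l'})}\\
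&\le14a\sum_{i,j,l,l'}|Z_{il,jl'}|^2\Big(\frac1{p_iy_l}+\frac1{p_jy_{l'}}\Big)\\
&=28a\operatorname{Tr}Z\pi^{-1}Z\le448\sqrt d\,a.
\end{aligned}\tag{18}
$$

*Step 3: combining the parts.* Let

$$
L=\int_0^\infty e^{-s(\omega+\sigma)/2}\,X\,e^{-s(\omega+\sigma)/2}\,ds .
$$

In the eigenbasis of $\omega+\sigma$ one sees that $\theta=\operatorname{Tr}LX=\operatorname{Tr}(\omega+\sigma)L^2$. Since $-(\omega+\sigma)\le X\le\omega+\sigma$, we have $\|L\|\le1$. Define

$$
\widehat L=(\mathcal N^*\otimes\mathrm{id})(L)-I\otimes\operatorname{Tr}_B[(\sigma_B\otimes I)L].
$$

Then $\operatorname{Tr}\widehat LZ'=\operatorname{Tr}L\widetilde{Z'}$ for every operator $Z'$ on $AB'$. Each of the two terms of $\widehat L$ is the image of $L$ under a unital completely positive map. So $\|\widehat L\|\le2$, and the Kadison–Schwarz inequality gives

$$
\|\widehat L\xi\|_2^2=\operatorname{Tr}Y\widehat L^2\le2\operatorname{Tr}\omega L^2+2\operatorname{Tr}\sigma L^2=2\theta .
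$$

Expand $Y=Z+\xi_2\xi^\dagger+\xi\xi_2^\dagger-\xi_2\xi_2^\dagger$. By (3), (18) and Cauchy–Schwarz,

$$
\theta=\operatorname{Tr}\widehat LY\le\sqrt{448\sqrt d\,a\,\theta}+\sqrt{8w\theta}+2w\le\frac\theta2+448\sqrt d\,a+10w .
$$

With (17) this gives $\theta\le896\sqrt d\,a+300\sqrt d\,b$. ∎

The outputs may have arbitrarily small eigenvalues. To pass from $\theta$ to the relative entropy uniformly in these eigenvalues, we need one more estimate, which may be crude in $d$.

**Lemma 3.4.** For $0<u\le\frac12$ we have $Q^u_\sigma(X)\le14\,u^{-1/2}d^2(a+b)$.

*Proof of Lemma 3.4.* For positive numbers with $y/y'\ge x/x'$, we claim that

$$
uxy+(1-u)x'y'\ge\tfrac14\sqrt u\,(x+x')y'.
$$

If $x\le x'$, the second term on the left suffices. If $x>x'$, the left side is at least $\sqrt{2u\,xyx'y'}\ge\sqrt{2u}\,xy'$, which also suffices. When $y/y'<x/x'$, the same claim holds with the letters $x$ and $y$ exchanged.

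Hence $Q^u_\sigma(X)\le4u^{-1/2}(\Sigma_1+\Sigma_2)$, where

$$
\Sigma_1=\sum\frac{|X_{kl,k'l'}|^2}{(x_k+x_{k'})y_{l'}},\qquad\Sigma_2=\sum\frac{|X_{kl,k'l'}|^2}{(y_l+y_{l'})x_{k'}} .
$$

Complete positivity and $\mathcal M(E_{jj})\le\sigma_{B'}/p_j$ imply

$$
\begin{pmatrix}\mathcal M(E_{ii})&\mathcal M(E_{ij})\\\mathcal M(E_{ij})^\dagger&\sigma_{B'}/p_j\end{pmatrix}\ge0 .
$$

Taking the Schur complement gives $\operatorname{Tr}\mathcal M(E_{ij})\sigma_{B'}^{-1}\mathcal M(E_{ij})^\dagger\le1/p_j$. Now (16) with $Z=Y$ yields

$$
\Sigma_1\le7a\sum_{i,j}\frac{p_ip_j}{p_i+p_j}\cdot\frac1{p_j}=\frac72\,ar^2 .
$$

Exchanging the channels gives $\Sigma_2\le\frac72br^2$. ∎

Since $X$ is Hermitian, $Q_P^u(X)=Q_P^{1-u}(X)$. So (4) reads

$$
I(B:B')_\omega=2\int_0^1\!\!\int_0^{1/2}(1-t)\,Q^u_{\sigma+tX}(X)\,du\,dt .
$$

We have two bounds on the integrand.

- Since $\sigma+tX\ge t(1-t)(\omega+\sigma)$ and $Q^u_P\le F_P/(2u)$, it is at most $\theta/(2ut)$.
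- Since $\sigma+tX\ge(1-t)\sigma$, it is at most $Q^u_\sigma(X)$.

Let $\varepsilon=d^{-3}$. Use the first bound where $u,t\ge\varepsilon$ and the second elsewhere. Lemmas 3.3 and 3.4 give

$$
\begin{aligned}
I(B:B')_\omega&\le9\theta(\ln d)^2+28d^2(a+b)\big(2\sqrt\varepsilon+\sqrt2\,\varepsilon\big)\\
&\le\big(8100(\ln d)^2+84\big)\sqrt d\,(a+b).
\end{aligned}
$$

Inserting this in (2) proves (ii), because $85\le1900(\ln2)^2$.

*End of Proof of Theorem 3.* ∎

# 5 Results

We now compare the channels of Theorems 1 and 2 with the limits of Theorem 3. Below, $c$ and $c'$ are positive absolute constants.

*Output dimension.* For $m\ge2$, use Setting II with the largest even output dimension not exceeding $m$. Its ratio is at least $(m-1)\ln2/204$. Hence

$$
\frac{m-1}{295}\le R_{\rm out}(m)\le22m+1. \tag{19}
$$

*Input dimension.* For $d\ge12$, use Setting I with $n=\lfloor d/3\rfloor$ and $K=\lfloor\sqrt{n\ln n}\rfloor$. Then $\chi(\mathcal W)=O(\sqrt{\ln d/d})$, so

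$$
c\sqrt{\frac d{\ln d}}\le R_{\rm in}(d)\le10^4\sqrt d\,(\ln d)^2. \tag{20}
$$

*Both dimensions.* Let $R(d,m)$ be the supremum under both constraints, and suppose $\mu=\min(m,\sqrt d)\ge4$. Use Setting I with $n=\lfloor d/3\rfloor$ and $K=\min(m-1,\lfloor\sqrt n\rfloor)$. Then

$$
c\,\frac\mu{\ln\mu}\le R(d,m)\le c'\mu(\ln\mu)^2. \tag{21}
$$

*The threshold for half a bit.* These bounds answer the question posed in the Introduction. Among pairs with $\chi(\mathcal N\otimes\mathcal M)\ge\frac12\ln2$, the infimum of $\max\{\chi(\mathcal N),\chi(\mathcal M)\}$ is $\Theta(1/m)$ for output dimension $m$ and $d^{-1/2+o(1)}$ for input dimension $d$. Theorem 3 gives the lower bounds, and two copies of $\mathcal W$ give the upper bounds.

*A single channel.* Theorem 2 gives $C(\mathcal W)\ge\frac14\ln2$. In Setting II, entangled inputs therefore multiply the optimal rate by $C(\mathcal W)/\chi(\mathcal W)\ge m/295$. In Setting I they multiply it by at least $c\sqrt{d/\ln d}$.

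# 6 Conclusions

Exact quasi-superactivation of the classical capacity is impossible. Its approximate form for the Holevo capacity is real, and its strength is linear in the output dimension. Up to logarithms, it is the square root of the input dimension. The optimal order is reached with a maximally entangled auxiliary input and a swap measurement.

The results have three limits. The unitaries in Theorem 1 are shown to exist but are not given explicitly. The two sides of (20) differ by a factor of order $(\ln d)^{5/2}$. Finally, the small individual quantities are Holevo capacities, so we make no claim about additivity of the regularized capacity $C$. The optimal order of the corresponding ratio for $C$, and for three or more channels, is not determined here.

# Supplementary Information

## A.1 The Quadratic Forms

The form $Q^u_{P,P'}$ is the quadratic form of the inverse of the map $X\mapsto uPX+(1-u)XP'$. This map is positive for the Hilbert–Schmidt inner product and increases with $P$ and $P'$. Monotonicity and homogeneity follow.

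Convexity of $x\mapsto1/x$ gives $F_P\le J_P$. Equation (3) is Cauchy–Schwarz applied to $\operatorname{Tr}PL^2=\frac12\sum_{i,j}(p_i+p_j)|L_{ij}|^2$.

The function $t\mapsto D(\sigma+tX\|\sigma)$ vanishes at $0$ together with its first derivative, and its second derivative is $J_{\sigma+tX}(X)$. Taylor's formula and $\sigma+tX\ge(1-t)\sigma$ give (4).

If $\omega\le2\sigma$, then $\sigma+tX\le(1+t)\sigma$. Inequality (5) follows from $\int_0^1\frac{1-t}{1+t}\,dt=2\ln2-1>\frac38$.

For (6), put $\delta_z=(p_z-q_z)/(p_z+q_z)$. The mutual information between a uniform choice of the two inputs and the measurement outcome is

$$
\frac14\sum_z(p_z+q_z)\big[(1+\delta_z)\ln(1+\delta_z)+(1-\delta_z)\ln(1-\delta_z)\big].
$$

The bracket is at least $\delta_z^2$, and this mutual information is at most $\chi(\mathcal N)$.

## A.2 Nets and Tails

The unit sphere of $\mathbb C^k$ has a $\frac14$-net with at most $9^{2k}$ points. Consider a form in three vector arguments, linear or conjugate linear in each. Its norm is at most four times the maximum of its real part over three such nets. Indeed, moving a maximizing triple into the nets loses at most three quarters of the norm.

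Let $u$ be uniform on the unit sphere of $\mathbb C^n$, and let $v$ be fixed. The even moments of $\operatorname{Re}\langle u,v\rangle$ are at most those of a centered Gaussian of variance $\|v\|_2^2/(2n)$, and its odd moments vanish. So for independent uniform $u_i$ and fixed $v_i$, the Chernoff bound gives

$$
\Pr\Big[\operatorname{Re}\sum_i\langle u_i,v_i\rangle>\tau\Big]\le\exp\Big(-\frac{n\tau^2}{\sum_i\|v_i\|_2^2}\Big).
$$

## A.3 Free Groups and Haar Unitaries

Let $\lambda$ be the left regular representation of the free group on $g_1,\dots,g_K$. We use three published results.

1. For sums over reduced words of length $k$, $\|\sum_gx_g\lambda(g)\|\le(k+1)\|x\|_2$ [24]. We apply this with $k=1$, and with $k=2$ to the distinct words $g_i^{-1}g_j$, $i\ne j$.

2. For matrices $b_j$ [25],
$$\Big\|\sum_jb_j\otimes\lambda(g_j)\Big\|\le2\max\Big\{\Big\|\sum_jb_j^\dagger b_j\Big\|,\Big\|\sum_jb_jb_j^\dagger\Big\|\Big\}^{1/2}.$$
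The right side is at most $2(\sum_j\|b_j\|^2)^{1/2}$.

3. Let $U_1,\dots,U_K$ be independent Haar unitaries whose dimension tends to infinity. Almost surely, the norm of every polynomial in the $U_i$ and $U_i^\dagger$ converges to the norm of the same polynomial in the $\lambda(g_i)$ and their adjoints [23]. The convergence extends to matrix coefficients of fixed size, because an injective $*$-homomorphism is completely isometric.

For a fixed set of words and a fixed coefficient size, these norms are Lipschitz functions of the coefficients, uniformly in the dimension. The convergence is therefore uniform on the unit sphere of coefficients. It holds simultaneously for $(U_i)$ and $(U_i^T)$, since both are independent Haar families. This gives the bounds used in the second part of the proof of Theorem 1.
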